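\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\dist}{\varrho}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\betti}{\mathrm{b}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Small subriemannian balls]{Small subriemannian balls \\ need not be contractible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer in the negative Montgomery's question whether small subriemannian balls are homeomorphic to euclidean balls. We construct a polynomial subriemannian structure of constant rank in which every ball about the origin, whatever its radius, has infinitely generated homology. We also give a smooth equiregular counterexample of step three, the least possible step, and a smooth structure on $\R^6$ in which the distance from the origin has local maxima arbitrarily near the origin.
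\end{abstract}

\maketitle

\section{Introduction}

Suppose that $X_1,\dots,X_k$ are vector fields that satisfy H\"ormander's condition, and that a wave governed by the associated sublaplacian is emitted from a point.
What is the shape of the region that it has reached a short time later?
Is this region a topological ball, or can the wave surround points at which it has not yet arrived?

Cowling and Martini \cite{CM} proved that the waves generated by a first-order operator are confined to the balls of its control distance, and they found several ways in which this distance differs from a riemannian one.
For a sublaplacian, the region reached is exactly the closed ball (see Section~\ref{sec:waves}).
Our questions therefore amount to one of the open problems in Montgomery's book \cite[Section 10.3]{Mon}: \emph{are all sufficiently small subriemannian balls with a given centre homeomorphic to euclidean balls?}

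There is good evidence for a positive answer.
Small balls are comparable to boxes \cite{NSW}; after rescaling they converge to the unit ball of the nilpotent approximation \cite{Bel}, and that ball is a topological ball by homogeneity.
Baryshnikov \cite{Bar} gave a positive answer in step two.
The best result known to us is that of Rizzi and Rovelli \cite{RR}, who give a full proof under an index condition on the abnormal minimisers of the nilpotent approximation; this condition holds in step two and in many other cases.
They point out that, in general, it is not even known whether small balls are contractible, or whether a small open ball is the interior of the corresponding closed ball.

We show that all these statements are false.
Our main result, Theorem~\ref{thm:poly}, is that \emph{there is a polynomial subriemannian structure of constant rank on $\R^{177}$ in which every open ball, closed ball and sphere about the origin has infinite total Betti number}.
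So real-analyticity does not help, and there need not be a single good radius.
It follows that the distance of an analytic structure, which is known not to be subanalytic in general \cite{ABCK}, need not be definable in any o-minimal structure.

Two smooth examples complement this result.
In Theorem~\ref{thm:stepthree}, we give an \emph{equiregular structure of step three} with arbitrarily small balls that are not contractible; hence the answer to Montgomery's question is always positive in step $s$ if and only if $s \leq 2$.
In Theorem~\ref{thm:cavity}, we give a structure of rank four on $\R^6$ in which \emph{the distance from the origin has local maxima arbitrarily near the origin}.
In this example, there are arbitrarily small spheres that are disconnected, and the second question of Rizzi and Rovelli also has a negative answer.

The three examples have a common mechanism.
A coordinate $z$ may be increased by running round a loop in either of two copies of a horizontal space, and it is wasteful to use both copies.
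A further coordinate $w$ takes the value $g$ if the first copy is used and $-g$ if the second is, where $g$ is a function that we may choose.
Thus, near its boundary, a ball consists of two thin sheets, which meet where $g$ vanishes, and an isolated meeting creates a hole.
In the smooth examples, $g$ is simply a function of $z$ with infinitely many zeros.
A polynomial cannot behave like this, so in the main example we use $z$ as a clock that drives thirteen oscillators, and arrange for $g$ to vanish when they are all in resonance.
The resonances are so numerous that they make infinitely many holes at each radius.

Some of our tools are classical.
We detect holes by the fixed point theory of P.~A.~Smith \cite{Bre}.
Our estimate for a clock that occasionally runs backwards, Lemma~\ref{lem:backwards}, is a variant of the argument of Liu and Sussmann \cite{LS} for the minimality of abnormal curves.
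Smooth structures with features at infinitely many scales were used recently to disprove the Sard conjecture \cite{LRT,WZ}; those papers concern endpoint maps rather than balls, and we do not use their results.
We treat the smooth examples first, because they are simpler.
We have not tried to minimise dimensions.

\subsection{Notation and Background}
All our structures live on $\R^n = \R^k \times \R^{n-k}$, with coordinates $(x,v)$, and are given by equations of the triangular form
\begin{equation}\label{eq:triangular}
\D v_i = \sum_{j=1}^k a_{ij}(x,v_1,\dots,v_{i-1}) \,\D x_j \qquad (1 \leq i \leq n-k),
\end{equation}
where the $a_{ij}$ are smooth.
The vector fields $X_j = \partial_{x_j} + \sum_i a_{ij} \partial_{v_i}$ are linearly independent at every point, and we declare them to be orthonormal.
The structure is \emph{polynomial} if the $a_{ij}$ are polynomials.
We write $\Lie$ for the $C^\infty$-module generated by the $X_j$ and their iterated brackets.
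It is closed under brackets, and H\"ormander's condition holds if it contains all the coordinate vector fields.
The structure is \emph{equiregular} if, for each $l$, the dimension of the span of the brackets of length at most $l$ is the same at all points.

A \emph{path} is an absolutely continuous map $x$ from $[0,1]$ to a euclidean space such that $x(0) = 0$ and the \emph{energy} $E(x) = \int_0^1 |x'(s)|^2 \,\D s$ is finite; a \emph{loop} is a path for which $x(1) = 0$.
Note that $|x(s)| \leq E(x)^{1/2}$ for all $s$.
By successive integration of \eqref{eq:triangular}, each path in $\R^k$ lifts to a unique horizontal curve from the origin, and lifts of paths of bounded energy remain in a bounded set.
We write $\dist(q)$ for the control distance from the origin to $q$, so $\dist(q)^2$ is the infimum of the energies of the paths whose lifts end at $q$, and set
\[
B(r) = \{\dist < r\}, \qquad \bar B(r) = \{\dist \leq r\} \qquad\text{and}\qquad S(r) = \{\dist = r\}.
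\]
When H\"ormander's condition holds, $\dist$ is finite and continuous, closed balls are compact, and the infimum is attained; see \cite[Section 4]{CM}.

The \emph{total Betti number} $\betti(Y)$ of a subset $Y$ of $\R^n$ is the sum of the dimensions of its \v{C}ech cohomology groups with coefficients in $\Z/2\Z$.
It is a homotopy invariant, equal to $1$ for a contractible space and to $2$ for a sphere.
For open sets, it may be computed using singular homology.

The letters $c$ and $\kappa$ denote small and large positive constants, whose values may change from line to line.
The negative part of a real function $f$ is written $f^-$.

\section{Symmetries and loops}

\subsection{Fixed points}
By a \emph{symmetry} of \eqref{eq:triangular}, we mean a linear automorphism of $\R^n$ that transforms $x$ orthogonally and takes horizontal curves to horizontal curves.
Symmetries preserve $\dist$.

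\begin{proposition}\label{prp:smith}
Suppose that $\Gamma$ is a group of symmetries whose order is a power of $2$, that $F$ is the subspace of its fixed points, and that $Y$ is one of $B(r)$, $\bar B(r)$ and $S(r)$.
If $Y \cap F$ has $l$ pairwise disjoint nonempty subsets that are relatively open and closed, then $\betti(Y) \geq l$.
\end{proposition}
\begin{proof}
The Smith--Floyd inequality \cite[Chapter III, Section 7]{Bre} states that, if an involution acts on a paracompact space of finite covering dimension, then the total Betti number of the fixed set is at most that of the space.
It applies to all subsets of $\R^n$.
A nontrivial $2$-group has a central subgroup of order $2$, and the quotient acts on the fixed set of this subgroup.
By induction, $\betti(Y) \geq \betti(Y \cap F)$, and $\check H^0(Y \cap F)$ has dimension at least $l$.
\end{proof}

\subsection{An isoperimetric problem}

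\begin{lemma}\label{lem:iso}
Suppose that $m$ is an even integer and $m \geq 4$.
There is a positive constant $c_m$ such that the polynomial one-form $\theta = c_m |\zeta|^{m-2} \Im(\bar\zeta \,\D\zeta)$ on $\C$ has the following properties:
\begin{enumerate}[(i)]
\item $\int_0^1 |\theta(\zeta')| \,\D s \leq E(\zeta)^{m/2}$ for all loops $\zeta$;
\item there is a loop $\gamma$ such that $|\gamma'| = 1$ and $\theta(\gamma') \geq 0$ almost everywhere, and $\int_\gamma \theta = 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functional $\zeta \mapsto \int_\zeta \theta$ is homogeneous of degree $m$, and it is weakly sequentially continuous on the Hilbert space of loops, since weak convergence implies uniform convergence.
Hence it has a positive maximum on the loops of energy at most $1$, and we choose $c_m$ so that this maximum is $1$.

Take a loop $\zeta$.
On each component of the open set where $\zeta \neq 0$, write $\zeta = \rho \E^{\I\phi}$, so $\theta(\zeta') = c_m \rho^m \phi'$, and replace $\phi$ by a primitive of $|\phi'|$.
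Neither the modulus nor the speed changes, so we obtain a loop $\zeta^*$ with the same energy, and $\int_{\zeta^*} \theta = \int_0^1 |\theta(\zeta')| \,\D s$.
This proves (i).

Now take a maximiser, and reparametrise it with constant speed; this does not increase the energy.
The resulting loop $\gamma$ has speed $1$ by maximality and homogeneity, and $\theta(\gamma') \geq 0$ by (i).
\end{proof}

The form $\theta$ is invariant under rotations, and vanishes along lines through $0$.

\subsection{Two competing loops}
Our next lemma says that, when two loops together nearly attain the isoperimetric bound, one of them has almost all the energy.

\begin{lemma}\label{lem:compete}
Suppose that $m \geq 3$, that $0 \leq \delta \leq 1$, and that $E_0$, $E_1$ and $E_2$ are nonnegative numbers such that $E_1 \geq E_2$,
\[
E_0 + E_1 + E_2 \leq r^2 \quad\text{and}\quad E_1^{m/2} + E_2^{m/2} \geq (1-\delta) r^m.
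\]
Then $E_0 + E_2 \leq 2\delta r^2$.
\end{lemma}
\begin{proof}
We may suppose that $r = 1$.
Then $1 - \delta \leq E_1^{m/2-1}(E_1 + E_2) \leq E_1^{1/2}$, whence $E_1 \geq 1 - 2\delta$.
\end{proof}

In two of our examples, the horizontal coordinates include two complex variables $\zeta_1$ and $\zeta_2$, and we write $\theta_i$ for the form $\theta$ in the variable $\zeta_i$.

\begin{lemma}\label{lem:brackets}
Suppose that two of the $X_j$ are the fields $\partial + \theta_i(\partial) V_i$, where $\partial$ is $\partial_{\Re\zeta_i}$ or $\partial_{\Im\zeta_i}$, and that $V_i$ has no $\zeta_i$ component and has coefficients that are independent of $\zeta_i$.
Then $\Lie$ contains $V_i$, $\partial_{\Re\zeta_i}$ and $\partial_{\Im\zeta_i}$.
\end{lemma}
\begin{proof}
The bracket of the two fields is $m c_m |\zeta_i|^{m-2} V_i$, and $m-2$ further brackets with the first field yield a nonzero constant multiple of $V_i$.
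The rest follows because $\Lie$ is a module.
\end{proof}

\section{Smooth structures}

Fix a smooth real function $\chi$ on $\R$, with compact support in $\left]1/2,2\right[$, such that $\chi(z) = 1 - z$ when $|z-1| \leq 1/4$.
Set $z_l = 4^{-l}$ and
\begin{equation}\label{eq:flat}
g(z) = \sum_{l=1}^\infty \E^{-l^2} \chi(z/z_l).
\end{equation}
The summands have disjoint supports.
The function $g$ is smooth and compactly supported, it vanishes to infinite order at $0$, and it has a simple zero at each $z_l$.

\subsection{An equiregular structure of step three}
We say that a loop in $\R^3$ is \emph{balanced} if the three integrals $\int (x_i \,\D x_j - x_j \,\D x_i)$ vanish.
By weak compactness, $\int x_1 x_2 \,\D x_3$ has a maximum $\Lambda$ on the balanced loops of energy at most $1$.
This maximum is positive: go to $(1,0,0)$, run round a circle in the plane $x_1 = 1$, return to the origin, and run backwards round the corresponding circle in the plane $x_1 = 0$.

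Consider $\R^{38}$, with coordinates $x_1,\dots,x_8$, $v_{ij}$ (where $1 \leq i < j \leq 8$), $z$ and $w$.
Set $\vartheta_1 = \Lambda^{-1} x_1 x_2 \,\D x_3$ and $\vartheta_2 = \Lambda^{-1} x_4 x_5 \,\D x_6$, and define a structure by
\begin{equation}\label{eq:stepthree}
\begin{aligned}
\D v_{ij} &= x_i \,\D x_j - x_j \,\D x_i, \\
\D z &= \vartheta_1 + \vartheta_2, \\
\D w &= g'(z) (\vartheta_1 - \vartheta_2) + x_7^2 \,\D x_8.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:stepthree}
The structure \eqref{eq:stepthree} is equiregular of step three.
For every $l$, there exists $h > 0$ such that, if $z_l < r^3 < z_l + h$, then $B(r)$ and $\bar B(r)$ are not contractible, and $S(r)$ is not homotopy equivalent to a sphere.
\end{theorem}
\begin{proof}
The $36$ fields $X_i$ and $[X_i,X_j]$, where $i < j$, are linearly independent everywhere, as we see from their $x$ and $v$ components.
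Further,
\[
[X_7,[X_7,X_8]] = 2\partial_w \quad\text{and}\quad [X_1,[X_2,X_3]] = \Lambda^{-1} (\partial_z + g'(z) \partial_w).
\]
Hence the growth vector is $(8,36,38)$ at every point.

We now describe some symmetries; in each case $v_{ij}$ transforms like $x_i \wedge x_j$.
We may change the signs of two of $x_1$, $x_2$ and $x_3$, of two of $x_4$, $x_5$ and $x_6$, or of $x_7$.
These maps generate a group of order $32$, which acts on the $x_i$ by eight distinct characters, and so acts on each $v_{ij}$ by a nontrivial character.
We may also exchange $(x_1,x_2,x_3)$ with $(x_4,x_5,x_6)$ while changing the signs of $x_8$ and $w$.
Altogether we obtain a group $\Gamma$ of order $64$, whose fixed subspace $F$ is the $z$ axis.
We identify $F$ with $\R$.

Take the path for which $(x_1,x_2,x_3)$ is a maximising balanced loop multiplied by $z_l^{1/3}$, and the other $x_i$ vanish.
Along its lift, $w = g(z)$, so the lift ends at the point $z_l$ of $F$.
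Hence $\dist(z_l) \leq z_l^{1/3} < r$.

We claim that $\dist(z_l - h) > r$ if $h$ is small enough.
Otherwise, there is a path of energy at most $r^2$ whose lift ends at $z_l - h$.
Write $E_1$, $E_2$ and $E_0$ for the energies of $(x_1,x_2,x_3)$, $(x_4,x_5,x_6)$ and $(x_7,x_8)$; by symmetry, we may suppose that $E_1 \geq E_2$.
The first two of these paths are balanced loops, so
\[
E_1^{3/2} + E_2^{3/2} \geq z_l - h \geq r^3 - 2h,
\]
and Lemma~\ref{lem:compete} shows that $E_0 + E_2 \leq 4h/r$.
Since $\vartheta_1 - \vartheta_2 = \D z - 2\vartheta_2$, integration of the last equation of \eqref{eq:stepthree} gives
\[
0 = g(z_l - h) - 2 \int g'(z) \,\vartheta_2 + \int x_7^2 \,\D x_8.
\]
Thus $|g(z_l - h)| \leq \kappa (E_0 + E_2)^{3/2} \leq \kappa h^{3/2}$, where the last constant depends only on $l$.
This is false for small $h$, because the zero $z_l$ is simple, and the claim is proved.

The point $z_l - h$ therefore separates $0$ from $z_l$ in both $B(r) \cap F$ and $\bar B(r) \cap F$.
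Moreover, $S(r)$ contains none of these three points, and meets each of the four intervals into which they divide $F$.
By Proposition~\ref{prp:smith}, the balls have total Betti number at least $2$, and the sphere has total Betti number at least $4$.
\end{proof}

Examples of every higher step are obtained by taking the product with a Carnot group.
Indeed, a ball in the product retracts onto the ball of the same radius in the first factor.

\subsection{Local maxima of the distance}
Take $m = 4$ in Lemma~\ref{lem:iso}.
Given a smooth function $f \colon \R \to \R$ such that $f(0) = 0$, we define a structure of rank four on $\C^2 \times \R^2$, with coordinates $(\zeta_1,\zeta_2,z,w)$, by
\begin{equation}\label{eq:six}
\begin{aligned}
\D z &= \theta_1 + \theta_2, \\
\D w &= \bigl(f'(z) + (\Re\zeta_2)^3\bigr) \theta_1 - \bigl(f'(z) + (\Re\zeta_1)^3\bigr) \theta_2.
\end{aligned}
\end{equation}
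By Lemma~\ref{lem:brackets}, $\Lie$ contains the four horizontal coordinate fields and the field $\partial_z + (f'(z) + (\Re\zeta_2)^3)\partial_w$.
Three brackets with $\partial_{\Re\zeta_2}$ produce $\partial_w$, and so H\"ormander's condition holds.
The map $(\zeta_1,\zeta_2,z,w) \mapsto (\zeta_2,\zeta_1,z,-w)$ is a symmetry.

\begin{lemma}\label{lem:bounds}
There are absolute constants $c$ and $\kappa$ with the following property.
If $|f'| \leq 1$ on $[-2,2]$ and $3/4 \leq z \leq 1$, then
\begin{equation}\label{eq:lower}
\dist(0,0,z,0)^2 \geq z^{1/2} + c\,|f(z)|^{2/3},
\end{equation}
and, provided that $|\zeta_1| \leq c$,
\begin{equation}\label{eq:upper}
\dist(\zeta_1,\zeta_2,z,w)^2 \leq z^{1/2} - c\,|\zeta_1| + \kappa\,|\zeta_2|^2 + \kappa\,|w - f(z)|^{2/3}.
\end{equation}
\end{lemma}
\begin{proof}
Write $r$ for $\dist(0,0,z,0)$.
If $r^4 > 2$, then \eqref{eq:lower} is clear, since $|f(z)| \leq 1$.
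Otherwise, take a minimising pair of loops, with energies $E_1$ and $E_2$; we may suppose that $E_1 \geq E_2$.
By Lemma~\ref{lem:iso}, the $z$ coordinate of the lift stays in $[-2,2]$, and $z \leq E_1^2 + E_2^2 \leq r^4$.
Lemma~\ref{lem:compete}, with $\delta = 1 - z/r^4$, gives $E_2 \leq 4(r^2 - z^{1/2})$.
Further,
\[
0 = f(z) + \int (\Re\zeta_2)^3 \,\theta_1 - \int \bigl(2f' + (\Re\zeta_1)^3\bigr) \theta_2,
\]
so $|f(z)| \leq \kappa E_2^{3/2}$, and \eqref{eq:lower} follows.

To prove \eqref{eq:upper}, we stop the loop $\gamma$ of Lemma~\ref{lem:iso} a little early.
Set $\tau(h) = \int_0^{1-h} \theta(\gamma') \,\D s$.
Since $|\gamma(s)| \leq 1 - s$, we see that $1 - \kappa h^4 \leq \tau(h) \leq 1$.
Choose a smooth nonnegative function $\phi$ with compact support in $\left]0,1\right[$ such that $\int_0^1 \phi^3 \theta(\gamma') \,\D s > 0$.
Then choose $h_0$ in $\left]0,1/4\right[$ such that $\phi$ vanishes on $[1-2h_0,1]$, $\tau(h) \geq (1-h)^2$ when $0 \leq h \leq h_0$, and $\gamma(1-h_0) \neq 0$.
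Finally, choose a smooth function $\psi$ that is $0$ on $[0,1-2h_0]$ and $1$ on $[1-h_0,1]$.

Set $\lambda(h) = (z/\tau(h))^{1/4}$, which lies in $[1/2,2]$ when $0 \leq h \leq h_0$.
Suppose that $|\zeta_1| \leq |\gamma(1-h_0)|/2$.
By continuity, there exists $h$ in $[0,h_0]$ such that $\lambda(h)\,|\gamma(1-h)| = |\zeta_1|$; then $|\zeta_1| \leq 2h$.
Consider the curve
\[
s \mapsto \bigl( \lambda(h) \E^{\I\beta} \gamma(s), \ \mu\,\phi(s) + \zeta_2\,\psi(s) \bigr) \qquad (0 \leq s \leq 1-h),
\]
where $\mu \in \R$ and the angle $\beta$ is chosen so that the curve ends at $(\zeta_1,\zeta_2)$.
Its second component moves along lines through $0$, so $\theta_2$ vanishes along it.
Hence its lift ends at $(\zeta_1,\zeta_2,z,w_\mu)$, where
\[
w_\mu = f(z) + \lambda(h)^4 \Bigl( \mu^3 \int_0^{1-h} \phi^3 \theta(\gamma') \,\D s + (\Re\zeta_2)^3 \int_0^{1-h} \psi^3 \theta(\gamma') \,\D s \Bigr).
\]
The equation $w_\mu = w$ has a solution for which $|\mu| \leq \kappa\,(|w - f(z)|^{1/3} + |\zeta_2|)$.
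When the curve is rescaled to $[0,1]$, its second component has energy at most $\kappa\,(\mu^2 + |\zeta_2|^2)$, while its first component has energy
\[
\lambda(h)^2 (1-h)^2 \leq z^{1/2}(1-h) \leq z^{1/2} - c\,|\zeta_1|.
\]
This proves \eqref{eq:upper}.
\end{proof}

\begin{theorem}\label{thm:cavity}
Consider the structure \eqref{eq:six} on $\R^6$, where $f$ is the function $g$ of \eqref{eq:flat}.
\begin{enumerate}[(i)]
\item The function $\dist$ has local maxima arbitrarily near the origin.
Hence there are arbitrarily small positive $r$ for which $B(r)$ is not the interior of $\bar B(r)$.
\item There are open intervals of radii $r$, accumulating at $0$, for which $S(r)$ is disconnected and the singular homology groups $H_5(B(r))$ and $H_5(\bar B(r))$ are nontrivial.
\end{enumerate}
\end{theorem}
\begin{proof}
Take a large integer $l$, and set $\lambda = z_l^{1/4}$ and $f(z) = \lambda^{-7} g(\lambda^4 z)$.
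The map $(\zeta_1,\zeta_2,z,w) \mapsto (\lambda\zeta_1,\lambda\zeta_2,\lambda^4 z,\lambda^7 w)$ takes the structure defined by $f$ to that defined by $g$, and multiplies distances by $\lambda$.
So it suffices to find a local maximum and an interval of radii for $f$, at distances close to $1$.
Since $g$ is flat at $0$, Lemma~\ref{lem:bounds} applies to $f$ when $l$ is large.
Moreover, $f(z) = \epsilon(1-z)$ on $[3/4,1]$, where $\epsilon = \lambda^{-7}\E^{-l^2}$, which tends to $0$ as $l$ tends to $\infty$.

Fix $c$ and $\kappa$ as in Lemma~\ref{lem:bounds}, and consider the compact convex set
\[
Q = \bigl\{ (\zeta_1,\zeta_2,z,w) : |\zeta_1|, |\zeta_2| \leq \epsilon^{3/2}, \ 1 - \epsilon^{3/2} \leq z \leq 1, \ |w| \leq \epsilon(1-z) \bigr\}.
\]
We estimate $\dist^2$ on $\partial Q$ using \eqref{eq:upper} and its image under the symmetry; note that $|w \pm f(z)|^{2/3} \leq 2\epsilon^{5/3}$ on $Q$.
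Where $w = \pm f(z)$, we find that $\dist^2 \leq 1 + \kappa\epsilon^3$.
Where $|\zeta_1|$, $|\zeta_2|$ or $1 - z$ is equal to $\epsilon^{3/2}$, we find that
\[
\dist^2 \leq 1 - \min\{c,1/2\}\,\epsilon^{3/2} + \kappa\epsilon^3 + 2\kappa\epsilon^{5/3} < 1.
\]
On the other hand, set $c_0 = (c/2)^3$ and $q = (0,0,1 - c_0\epsilon^2,0)$.
This is an interior point of $Q$, and by \eqref{eq:lower},
\[
\dist(q)^2 \geq 1 - c_0\epsilon^2 + c\,c_0^{2/3}\epsilon^2 = 1 + c_0\epsilon^2 > 1 + \kappa\epsilon^3.
\]
Therefore the maximum $r$ of $\dist$ on $Q$ is attained at an interior point of $Q$.
This point lies in the interior of $\bar B(r)$ but not in $B(r)$, which proves (i).

Now suppose that $1 + \kappa\epsilon^3 < r^2 < 1 + c_0\epsilon^2$.
Both $B(r)$ and $\bar B(r)$ contain $\partial Q$ and omit $q$, and $\partial Q$ is a $5$-sphere that is homologically nontrivial in $\R^6 \setminus \{q\}$.
Further, $S(r)$ misses $\partial Q$, but meets both the interior and the exterior of $Q$.
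This proves (ii).
\end{proof}

\section{A control system with many resonances}\label{sec:system}

We now construct the polynomial that replaces the function \eqref{eq:flat}.

\subsection{The system}
The index $j$ runs from $0$ to $12$.
The \emph{input} $Y \in \R^{40}$ consists of real numbers $\alpha$ and $\beta_j$ and complex numbers $y_j$.
The \emph{state} $q \in \R^{132}$ consists of real numbers $z$, $a$ and $p_j$, complex numbers $\xi_j$ and $\eta_j$, and vectors $v_j = (v_{j1},\dots,v_{j5})$ in $\R^5$.
The equations are
\begin{equation}\label{eq:system}
\begin{gathered}
\D a = \alpha \,\D z, \qquad \D p_j = \beta_j \,\D z, \qquad \D\xi_j = y_j \,\D z, \qquad \D\eta_j = \xi_j \,\D z, \\
\D v_j = \bigl( |\xi_j|^2, \ |\eta_j|^2, \ \Im(\xi_j\bar\eta_j), \ z^2 \Im\xi_j, \ z^2 \Re\eta_j \bigr) \,\D z.
\end{gathered}
\end{equation}
We abbreviate them to $\D q = V \,\D z$, where $V$ is a polynomial vector field on $\R^{40} \times \R^{132}$ whose $Y$ components are $0$ and whose $z$ component is $1$.
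A \emph{trajectory} is a pair of functions $Y$ and $q$ on $[0,1]$, with $Y$ continuous and $q$ absolutely continuous, such that $q(0) = 0$ and $q' = V z'$.
We think of $z$ as a clock, but we do not require it to increase.

\begin{lemma}\label{lem:generate}
Suppose that a $C^\infty$-module of vector fields is closed under brackets and contains $V$ and the coordinate fields of $Y$.
Then it contains the coordinate fields of $q$.
\end{lemma}
\begin{proof}
The brackets of the coordinate fields of $Y$ with $V$ are the coordinate fields of $a$, $p_j$ and $\xi_j$.
Fix $j$, write $\xi_j = \xi_R + \I\xi_I$ and $\eta_j = \eta_R + \I\eta_I$, and abbreviate $\partial_{v_{jl}}$ to $\partial_l$.
The module contains
\begin{align*}
W_R &= [\partial_{\xi_R},V] = \partial_{\eta_R} + 2\xi_R\partial_1 - \eta_I\partial_3, \\
W_I &= [\partial_{\xi_I},V] = \partial_{\eta_I} + 2\xi_I\partial_1 + \eta_R\partial_3 + z^2\partial_4.
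\end{align*}
Since $[\partial_{\xi_R},W_R] = 2\partial_1$ and $[W_R,W_I] = 2\partial_3$, it also contains $\partial_1$, $\partial_3$, $\partial_{\eta_R}$ and $W = \partial_{\eta_I} + z^2\partial_4$.
Next,
\[
[\partial_{\eta_R},V] = 2\eta_R\partial_2 + \xi_I\partial_3 + z^2\partial_5 \quad\text{and}\quad [W,V] = 2\eta_I\partial_2 - \xi_R\partial_3 - 2z\partial_4.
\]
One more bracket with $\partial_{\eta_R}$ gives $\partial_2$, so the module contains $z^2\partial_5$ and $z\partial_4$.
Brackets with $V$ now give $\partial_5$ and $\partial_4$, and we obtain $\partial_{\eta_I}$ from $W$.
Finally, we obtain $\partial_z$ from $V$.
\end{proof}

\subsection{The polynomial}
Given a trajectory and real constants $A$ and $\Omega$, set
\begin{equation}\label{eq:uP}
\begin{aligned}
u_j &= \eta_j + A\bigl(1 + \I\Omega z - \tfrac12 \Omega^2 z^2\bigr), \\
P_j &= \xi_j - \I\Omega\eta_j + \tfrac{\I}{2} A\Omega^3 z^2.
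\end{aligned}
\end{equation}
Then $u_j(0) = A$, and it follows from \eqref{eq:system} that
\begin{equation}\label{eq:oscillator}
\D(\E^{-\I\Omega z} u_j) = \E^{-\I\Omega z} P_j \,\D z.
\end{equation}
Thus $u_j$ is an oscillator with frequency $\Omega$ and forcing term $P_j$.
We will read $A$ and $\Omega$ from the final state.
On the set where $z a p_0 \neq 0$, define $\nu_j = p_j/a$, $\omega_j = 2\pi\nu_j/z$, and
\begin{align*}
G_j &= v_{j1} + \omega_j^2 v_{j2} - 2\omega_j v_{j3} + a\omega_j^3 v_{j4} - a\omega_j^4 v_{j5} + \tfrac{1}{20} a^2\omega_j^6 z^5, \\
H_j &= \eta_j + a\bigl(\I\omega_j z - \tfrac12 \omega_j^2 z^2\bigr), \\
R_1 &= a\nu_0^9 - 1, \\
R_2 &= z - \sum_{j=1}^{12} \nu_j \nu_0^{-j}.
\end{align*}
By expanding $|P_j|^2$, we see that if $A = a(q(1))$ and $\Omega = \omega_j(q(1))$, then
\begin{equation}\label{eq:GH}
G_j(q(1)) = \int_0^1 |P_j|^2 z' \,\D s \quad\text{and}\quad H_j(q(1)) = u_j(1) - A.
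\end{equation}
Each of $G_j$, $H_j$, $R_1$ and $R_2$ becomes a polynomial when multiplied by $(z a p_0)^{12}$.
Hence
\begin{equation}\label{eq:Phi}
\Phi = (z a p_0)^{26} \Bigl( R_1^2 + R_2^2 + \sum_{j=0}^{12} \bigl( G_j^2 + |H_j|^2 \bigr) \Bigr)
\end{equation}
is a real polynomial on $\R^{132}$, and $\Phi(0) = 0$.

Suppose for a moment that the clock increases and that $G_j$ and $H_j$ vanish at the final state.
Then the oscillator is unforced and returns to its initial position, so $\nu_j$ is an integer.
If $R_2$ also vanishes, then $\nu_1,\dots,\nu_{12}$ are the digits of $z$ in base $\nu_0$.
We need a quantitative version of this observation for clocks that may run backwards.

\subsection{Clocks that run backwards}

\begin{lemma}\label{lem:backwards}
Suppose that $z \colon [0,1] \to \R$ and $f \colon [0,1] \to \C$ are absolutely continuous, that $|f'| \leq L|z'|$ almost everywhere, and that $8b \leq z(1) - z(0)$, where $b = \int_0^1 (z')^- \,\D s$.
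Then
\[
\int_0^1 |f|^2 z' \,\D s \geq -512\,L^2 b^3.
\]
\end{lemma}
\begin{proof}
Write $M$ for the maximum of $|f|$.
Since $z' = |z'| - 2(z')^-$,
\[
\int_0^1 |f|^2 z' \,\D s \geq \int_0^1 |f|^2 |z'| \,\D s - 2M^2 b.
\]
If $M \leq 16Lb$, then we are done.
Otherwise, choose an interval $I$ that contains a point where $|f| = M$ and satisfies $\int_I |z'| \,\D s = 8b$.
On this interval, $|f| \geq M - 8Lb \geq M/2$, and so the right-hand side above is nonnegative.
\end{proof}

\begin{proposition}\label{prp:resonance}
For all $\kappa_0 \geq 1$, there exists $\kappa$ such that the following holds for all sufficiently large $K$.
Set $\delta = K^{-11}$, and suppose that a trajectory satisfies
\[
\max |Y| \leq \kappa_0\delta^{1/2}, \qquad \int_0^1 |z'| \,\D s \leq \kappa_0 \qquad\text{and}\qquad \int_0^1 (z')^- \,\D s \leq \kappa_0\delta.
\]
Suppose also that, at the final state,
\[
z \geq \kappa_0^{-1}, \quad \tfrac12 \leq K^9 a \leq 2, \quad p_0 \neq 0, \quad |\nu_j| \leq \kappa_0 K \quad\text{and}\quad |G_j|, |H_j| \leq \delta^4.
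\]
Then the final value of $\nu_j$ is within $\kappa\delta$ of an integer.
\end{proposition}
\begin{proof}
Write $T$, $A$, $\nu$ and $\Omega$ for the final values of $z$, $a$, $\nu_j$ and $\omega_j$, and define $u_j$ and $P_j$ by \eqref{eq:uP}.
Then $|\Omega| \leq \kappa K$ and $A|\Omega|^3 \leq \kappa K^{-6} \leq \kappa\delta^{1/2}$.
By \eqref{eq:system}, $|\xi_j|$ and $|\eta_j|$ are at most $\kappa\delta^{1/2}$ along the trajectory, whence
\[
|P_j| \leq \kappa K\delta^{1/2} \quad\text{and}\quad |P_j'| = |y_j - \I\Omega\xi_j + \I A\Omega^3 z|\,|z'| \leq \kappa K\delta^{1/2}|z'|.
\]
Set
\[
\mu = \frac{1}{T} \int_0^1 \E^{-\I\Omega z} P_j z' \,\D s \quad\text{and}\quad f = \E^{-\I\Omega z} P_j - \mu.
\]
Then $\int_0^1 f z' \,\D s = 0$ and $|f'| \leq \kappa K^2\delta^{1/2}|z'|$.
By \eqref{eq:GH} and Lemma~\ref{lem:backwards},
\[
\delta^4 \geq \int_0^1 |P_j|^2 z' \,\D s = T|\mu|^2 + \int_0^1 |f|^2 z' \,\D s \geq T|\mu|^2 - \kappa K^4\delta^4,
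\]
so $|\mu| \leq \kappa K^2\delta^2$.
On the other hand, by \eqref{eq:oscillator} and \eqref{eq:GH},
\[
T\mu = \E^{-2\pi\I\nu}\bigl(A + H_j(q(1))\bigr) - A.
\]
Therefore $|\E^{-2\pi\I\nu} - 1| \leq \kappa A^{-1} K^2\delta^2 \leq \kappa K^{11}\delta^2 = \kappa\delta$.
\end{proof}

\section{A polynomial structure}

Take $m = 100$ in Lemma~\ref{lem:iso}, and take $V$ and $\Phi$ as in Section~\ref{sec:system}.
We work on $\R^{177}$, with the $44$ horizontal coordinates $(\zeta_1,\zeta_2,Y) \in \C^2 \times \R^{40}$ and the remaining coordinates $(q,w) \in \R^{132} \times \R$.
The structure is given by
\begin{equation}\label{eq:poly}
\begin{aligned}
\D q &= V\,(\theta_1 + \theta_2), \\
\D w &= \bigl(V\Phi + (\Re\zeta_2)^m\bigr)\theta_1 - \bigl(V\Phi + (\Re\zeta_1)^m\bigr)\theta_2,
\end{aligned}
\end{equation}
where $V\Phi$, the derivative of $\Phi$ along $V$, is a polynomial in $Y$ and $q$.
This structure is polynomial and has the triangular form \eqref{eq:triangular}.
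Along the lift of any path, $\D z = \theta_1 + \theta_2$ and $(Y,q)$ is a trajectory of \eqref{eq:system}, so $\D\Phi = V\Phi\,(\theta_1 + \theta_2)$.
Consequently,
\begin{equation}\label{eq:w}
w(1) = \Phi(q(1)) + \int (\Re\zeta_2)^m \,\theta_1 - \int \bigl(2V\Phi + (\Re\zeta_1)^m\bigr)\theta_2.
\end{equation}

\begin{theorem}\label{thm:poly}
The polynomial structure \eqref{eq:poly} satisfies H\"ormander's condition, and
\[
\betti(B(r)) = \betti(\bar B(r)) = \betti(S(r)) = \infty
\]
for all $r > 0$.
In particular, no ball of positive radius about the origin is contractible, or even homotopy equivalent to a finite complex.
\end{theorem}
\begin{proof}
The coordinate fields of $Y$ are among the $X_j$.
By Lemma~\ref{lem:brackets}, $\Lie$ also contains the coordinate fields of $\zeta_1$ and $\zeta_2$ and the field $V + (V\Phi + (\Re\zeta_2)^m)\partial_w$.
After $m$ brackets with $\partial_{\Re\zeta_2}$, we obtain $\partial_w$, and hence $V$.
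H\"ormander's condition follows from Lemma~\ref{lem:generate}.

Since $m$ is even, we may change the sign of $\zeta_1$ or of $\zeta_2$; we may also exchange $\zeta_1$ and $\zeta_2$ while changing the sign of $w$.
These symmetries generate a group of order $8$, whose fixed subspace is
\[
F = \{ \zeta_1 = \zeta_2 = 0, \ w = 0 \}.
\]

Fix $r > 0$; from now on, constants may depend on $r$.
Take a large integer $K$, and set
\[
\delta = K^{-11}, \qquad A = K^{-9} \qquad\text{and}\qquad T = K^{-12} \bigl\lfloor K^{12} (1 - \delta/2) r^m \bigr\rfloor.
\]
By expanding in base $K$, we may write $T = \sum_{j=1}^{12} n_j K^{-j}$, where the $n_j$ are integers, $0 \leq n_1 \leq r^m K$, and $0 \leq n_j < K$ when $j \geq 2$.
Set $n_0 = K$.
We define $U_K$ to be the set of points of $F$ at which
\begin{equation}\label{eq:U}
z > (1-\delta) r^m, \qquad A/2 < a < 2A \qquad\text{and}\qquad |\nu_j - n_j| < 1/2 \quad (0 \leq j \leq 12),
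\end{equation}
and $C_K$ to be the set defined by the corresponding weak inequalities.
Then $U_K$ is open in $F$, $C_K$ is closed, and the sets $U_K$ are pairwise disjoint, because of the condition on $\nu_0$.
We will show that, when $K$ is large enough,
\begin{enumerate}[(a)]
\item $U_K$ meets $B(r)$;
\item $C_K \cap \bar B(r) \subseteq U_K$;
\item $U_K$ meets $S(r)$.
\end{enumerate}
It then follows that the sets $U_K$ cut out infinitely many disjoint nonempty relatively open and closed subsets of each of $B(r) \cap F$, $\bar B(r) \cap F$ and $S(r) \cap F$, and the theorem is a consequence of Proposition~\ref{prp:smith}.

To prove (a), take $\zeta_1 = T^{1/m}\gamma$ and $\zeta_2 = 0$, where $\gamma$ is the loop of Lemma~\ref{lem:iso}.
Then $z$ increases from $0$ to $T$, and $|z'| \leq \kappa$.
Set $\Omega_j = 2\pi n_j/T$, and define the input as a function of the clock by
\[
\alpha = 2Az/T^2, \qquad \beta_j = n_j\alpha \qquad\text{and}\qquad y_j = A\Omega_j^2 (1 - \E^{\I\Omega_j z}).
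\]
Then $Y(0) = 0$ and $|Y'| \leq \kappa AK^3$, so $E(Y) \leq \kappa K^{-12}$.
The final values of $a$, $\nu_j$ and $\omega_j$ are $A$, $n_j$ and $\Omega_j$, whence $R_1$ and $R_2$ vanish at the final state.
Two integrations show that
\[
\eta_j = A\bigl(\E^{\I\Omega_j z} - 1 - \I\Omega_j z + \tfrac12\Omega_j^2 z^2\bigr).
\]
Thus, in the notation of \eqref{eq:uP}, $u_j = A\E^{\I\Omega_j z}$ and $P_j = 0$, and $G_j$ and $H_j$ vanish at the final state by \eqref{eq:GH}.
Hence $\Phi(q(1)) = 0$, and $w(1) = 0$ by \eqref{eq:w}.
Since $K^{-12} = \delta/K$, the lift ends in $U_K$ when $K$ is large, and the total energy is at most
\[
T^{2/m} + \kappa K^{-12} \leq (1 - \delta/m) r^2 + \kappa\delta/K < r^2.
\]

To prove (b), take a path of energy at most $r^2$ whose lift ends in $C_K$.
Write $E_1$, $E_2$ and $E_0$ for the energies of $\zeta_1$, $\zeta_2$ and $Y$; by symmetry, we may suppose that $E_1 \geq E_2$.
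As $\zeta_1$ and $\zeta_2$ are loops, Lemma~\ref{lem:iso} shows that
\begin{equation}\label{eq:clock}
(1-\delta) r^m \leq z(1) \leq \int_0^1 |z'| \,\D s \leq E_1^{m/2} + E_2^{m/2} \leq r^m.
\end{equation}
Hence $\int_0^1 (z')^- \,\D s \leq \delta r^m/2$.
Further, $E_0 + E_2 \leq 2\delta r^2$ by Lemma~\ref{lem:compete}, so $|Y|$ and $|\zeta_2|$ are at most $\kappa\delta^{1/2}$, and $\int_0^1 |\theta_2(\zeta_2')| \,\D s \leq \kappa\delta^{m/2}$.
The lift stays in a bounded set that depends only on $r$, and $w(1) = 0$, so \eqref{eq:w} implies that
\[
|\Phi(q(1))| \leq \kappa\delta^{m/2} = \kappa K^{-550}.
\]
On $C_K$, we have $z a p_0 = z a^2\nu_0 \geq cK^{-17}$.
By \eqref{eq:Phi}, the final values of $|G_j|$, $|H_j|$, $|R_1|$ and $|R_2|$ are all at most
\[
\kappa K^{17 \cdot 13} K^{-275} = \kappa K^{-54},
\]
which is less than $\delta^4$ when $K$ is large.

We may now apply Proposition~\ref{prp:resonance}.
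It shows that, at the final state, each $\nu_j$ is within $\kappa\delta$ of an integer, and this integer must be $n_j$.
The bound on $R_1$ then gives $A/2 < a < 2A$.
Finally, the gradient of $\sum_{j=1}^{12} \nu_j\nu_0^{-j}$ is at most $\kappa/K$ on the cube where $|\nu_j - n_j| \leq 1/2$ for all $j$, and so the bound on $R_2$ gives $|z - T| \leq \kappa\delta/K$.
Therefore
\[
z \geq (1 - \delta/2) r^m - \kappa\delta/K > (1-\delta) r^m.
\]
All the inequalities \eqref{eq:U} hold, and (b) is proved.

To prove (c), start at a point of $U_K \cap B(r)$ and increase its $z$ coordinate, keeping the other coordinates fixed.
We remain in $U_K$, but we are outside $\bar B(r)$ once $z > r^m$, by \eqref{eq:clock}.
Since $\dist$ is continuous, we cross $S(r)$.
\end{proof}

\begin{corollary}
For the structure \eqref{eq:poly}, no ball or sphere of positive radius about the origin is definable in an o-minimal expansion of the real field.
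Neither is the restriction of $\dist$ to any neighbourhood of the origin.
\end{corollary}
\begin{proof}
Each of these balls and spheres meets the linear subspace $F$ in a set with infinitely many connected components, whereas definable sets have finitely many \cite[Chapter 3]{vdD}.
\end{proof}

\section{Finite propagation speed}\label{sec:waves}

\subsection{The region reached by a wave}
Take a structure of the form \eqref{eq:triangular} that satisfies H\"ormander's condition, and set $Df = (X_1 f,\dots,X_k f)$.
The $X_j$ are divergence-free, so $D^+D = -\sum_j X_j^2$.
Since closed balls are compact, this operator is essentially self-adjoint \cite[Section 7.2]{CM}; we write $L$ for its closure.

We say that a point $q$ is \emph{reached by time $t$} if, for all $t' > t$ and all neighbourhoods $U$ of the origin and $W$ of $q$, there exist $s$ in $[0,t'[$ and $f$ in $C_{\mathrm c}^\infty(U)$ such that $\cos(sL^{1/2})f$ does not vanish on $W$.
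The next result is a standard consequence of finite propagation speed and heat kernel asymptotics.

\begin{proposition}
The set of points that are reached by time $t$ is $\bar B(t)$.
\end{proposition}
\begin{proof}
No point outside $\bar B(t)$ is reached, by \cite[Section 7.2]{CM}.
Conversely, suppose that $q$ is not reached, and take $t'$, $U$ and $W$ for which the definition fails.
Take nonnegative $f$ in $C_{\mathrm c}^\infty(U)$ and $h$ in $C_{\mathrm c}^\infty(W)$ such that $f(0) > 0$ and $h(q) > 0$.
By the spectral theorem,
\[
\langle \E^{-\sigma L} f, h \rangle = \frac{1}{\sqrt{\pi\sigma}} \int_{t'}^\infty \E^{-s^2/4\sigma} \langle \cos(sL^{1/2}) f, h \rangle \,\D s = O\bigl(\E^{-t'^2/4\sigma}\bigr)
\]
as $\sigma \to 0$.
The heat kernel $p_\sigma$ is positive, and $-4\sigma\log p_\sigma$ converges locally uniformly to the square of the control distance \cite{Lea,BN}.
Hence $\dist(q) \geq t' > t$.
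\end{proof}

Thus, in the structure of Theorem~\ref{thm:cavity}, there are arbitrarily small times at which the wave from the origin encloses points that it has not reached.
In the structure of Theorem~\ref{thm:poly}, the region reached has infinite total Betti number at every positive time.

\subsection{Remaining questions}
The structure \eqref{eq:poly} is not equiregular, and the structure \eqref{eq:stepthree} is not real-analytic.
We do not know whether small balls are topological balls when both conditions hold, for instance, for left-invariant structures on Lie groups.
Our examples also leave open the cases of dimension less than six and of rank less than four.

\begin{thebibliography}{99}

\bibitem{ABCK} A.~Agrachev, B.~Bonnard, M.~Chyba and I.~Kupka, \emph{Sub-Riemannian sphere in Martinet flat case}, ESAIM Control Optim. Calc. Var. \textbf{2} (1997), 377--448.

\bibitem{BN} I.~Bailleul and J.~Norris, \emph{Diffusion in small time in incomplete sub-Riemannian manifolds}, Anal. PDE \textbf{15} (2022), 63--84.

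\bibitem{Bar} Yu.~Baryshnikov, \emph{On small Carnot--Carath\'eodory spheres}, Geom. Funct. Anal. \textbf{10} (2000), 259--265.

\bibitem{Bel} A.~Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, Sub-Riemannian Geometry, Progr. Math., vol.~144, Birkh\"auser, Basel, 1996, pp.~1--78.

\bibitem{Bre} G.~E. Bredon, \emph{Introduction to Compact Transformation Groups}, Academic Press, New York, 1972.

\bibitem{CM} M.~G. Cowling and A.~Martini, \emph{Sub-Finsler geometry and finite propagation speed}, Trends in Harmonic Analysis, Springer INdAM Ser., vol.~3, Springer, Milan, 2013, pp.~147--205.

\bibitem{vdD} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, London Math. Soc. Lecture Note Ser., vol.~248, Cambridge Univ. Press, Cambridge, 1998.

\bibitem{Lea} R.~L\'eandre, \emph{Minoration en temps petit de la densit\'e d'une diffusion d\'eg\'en\'er\'ee}, J. Funct. Anal. \textbf{74} (1987), 399--414.

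\bibitem{LRT} A.~Lerario, L.~Rizzi and D.~Tiberio, \emph{A sub-Riemannian endpoint map with no regular values}, preprint (2026), arXiv:2609.05991.

\bibitem{LS} W.~Liu and H.~J. Sussmann, \emph{Shortest paths for sub-Riemannian metrics on rank-two distributions}, Mem. Amer. Math. Soc. \textbf{118} (1995), no.~564.

\bibitem{Mon} R.~Montgomery, \emph{A Tour of Subriemannian Geometries, Their Geodesics and Applications}, Math. Surveys Monogr., vol.~91, Amer. Math. Soc., Providence, RI, 2002.

\bibitem{NSW} A.~Nagel, E.~M. Stein and S.~Wainger, \emph{Balls and metrics defined by vector fields. I. Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{RR} L.~Rizzi and G.~Rovelli, \emph{Topology and regularity of small sub-Riemannian balls under an index condition}, preprint (2026), arXiv:2610.38962.

\bibitem{WZ} B.~Wang and I.~Zelenko, \emph{An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps}, preprint (2026), arXiv:2610.24080.

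\end{thebibliography}

\end{document}
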